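# Topological embeddability of finite simplicial complexes is $\Sigma^1_1$-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathrm{TOP}_{k\to d}$ be the problem of deciding whether a finite simplicial complex of dimension at most $k$ has a topological embedding into $\mathbb R^d$. For $k\le d-3$ it agrees with the piecewise linear (PL) problem, and so it is semidecidable. We prove that in all remaining cases with $d\ge5$ it is $\Sigma^1_1$-complete. Thus neither embeddability nor nonembeddability has finite certificates, and the problem remains unsolvable with an oracle for all true statements of arithmetic. It follows that, for $d\ge5$, topological and PL embeddability coincide exactly when $k\le d-3$, and that some finite $3$-dimensional complex embeds into $\mathbb R^5$ but has no computable embedding. The proof encodes an infinite computation in the fundamental group of the complement, near a single wild vertex.

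## 1. Introduction

How hard is it to tell whether a finite simplicial complex is homeomorphic to a subset of $\mathbb R^d$? Matoušek, Tancer, and Wagner [MTW] began the systematic algorithmic study of this question. They name topological embeddings as their main interest, but formulate the problem for PL embeddings, which have finite descriptions. Here we return to topological embeddings, that is, to arbitrary injective continuous maps.

For fixed $k\le d$, the input of $\mathrm{TOP}_{k\to d}$ is a finite simplicial complex $K$ with $\dim K\le k$, and the question is whether $|K|$ embeds topologically into $\mathbb R^d$. The PL version is denoted by $\mathrm{EMBED}_{k\to d}$.

**Semidecidable cases.** The problem $\mathrm{EMBED}_{k\to d}$ is always semidecidable, since one can search through all subdivisions and all rational positions of their vertices. By a theorem of Bryant [Bry], the two problems coincide for $k\le d-3$. They are solvable in polynomial time for $2d\ge3k+3$ [ČKV]. For $d\le3$ they also coincide and are decidable [MTW, MSTW].

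**Hardness.** In [MTW], $\mathrm{EMBED}_{k\to d}$ is shown to be NP-hard for $d\ge4$ and $2d<3k+3$, and undecidable for $d\ge5$ and $k\ge d-1$. No lower bound for the PL problem can go beyond the halting problem. The topological problem turns out to be as hard as its definition allows.

**Theorem 1.1.** *For every $d\ge5$ and $d-2\le k\le d$, the problem $\mathrm{TOP}_{k\to d}$ is $\Sigma^1_1$-complete.*

All of our hard instances are obtained from one fixed $(d-2)$-dimensional complex by attaching cells of dimensions $1$ and $2$.

Appendix C of [MTW] reports a $4$-dimensional complex, due to Rourke, that embeds into $\mathbb R^5$ topologically but not PL. It asks for which $(k,d)$ the two notions coincide. We obtain the answer for all $d\ge5$.

**Corollary 1.2.** *For $d\ge5$, topological and PL embeddability of $k$-dimensional complexes into $\mathbb R^d$ coincide if and only if $k\le d-3$.*

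The embeddings that are needed cannot even be described by an algorithm that approximates them.

**Corollary 1.3.** *For every $d\ge5$ there is a finite complex of dimension at most $d-2$ that embeds into $\mathbb R^d$ but has no computable embedding, and indeed no hyperarithmetical one.*

Let us indicate where the complexity comes from. Our complex contains a codimension-two part $A$ and a disjoint $2$-dimensional part $X$, which are forced to be linked. Cells attached to $X$ represent a finite system of equations, and an embedding solves this system in the fundamental group of the complement of $A$. If $A$ has a wild point, this group can be infinitely generated, and its elements can store power series. We write equations whose power series solutions are the infinite computations of a machine.

**Discussion.** Table 1 summarizes the situation.

| | $d\le3$ | $d=4$ | $d\ge5$ |
|---|---|---|---|
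| $k\le d-3$ | decidable | always embeddable | semidecidable |
| $k\ge d-2$ | decidable | ? | **$\Sigma^1_1$-complete** |

*Table 1. The problem $\mathrm{TOP}_{k\to d}$. The question mark means that we do not know whether it is semidecidable.*

One aim of the hardness results in [MTW] was to show that no simple characterization of embeddability should be expected. Theorem 1.1 excludes every characterization expressible in first-order arithmetic. This covers the existence of any finite checkable structure, the vanishing of any computable sequence of obstructions, and all finite logical combinations of such conditions.

Our proof does not reach $d=4$. It uses general position for discs, and it needs a prescribed group to occur in the complement of a polyhedron in $S^{d-1}$.

**Related work.** Filakovský, Wagner, and Zhechev [FWZ] announced the undecidability of PL embeddability for most dimensions outside the metastable range, and Skopenkov [Sko] pointed out a gap in the proof. We use none of their results. Quantitative consequences of undecidability appear in [FK], and an infinite sequence of obstructions to topological embeddability in [AK].

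Several of our tools have a long history.

- Stallings' theorem on homology and central series [Sta2] was applied to embeddability by Freedman, Krushkal, and Teichner [FKT]. Lemma 4.3 is a form of it.
- The homomorphisms of Section 4 belong to Bousfield's theory of homological localization [Bou]. Levine [Lev] connected finite systems of group equations with link concordance. Dror Farjoun, Orr, and Shelah [FOS] described Bousfield's localization by infinite systems. This contrast motivates our construction.
- Wild codimension-two embeddings without PL substitutes go back to Giffen and Matsumoto; see [Mat].
- Power series equations in which each unknown depends on prescribed variables were studied in [BDLD].

## 2. Preliminaries

**Analytic sets.** A set of integers is $\Sigma^1_1$ if it has the form $\{n:\exists f\in\mathbb N^{\mathbb N}\ \varphi(n,f)\}$ with $\varphi$ arithmetical. It is *$\Sigma^1_1$-complete* if, in addition, every $\Sigma^1_1$ set many-one reduces to it. A complete set is not $\Pi^1_1$, that is, its complement is not $\Sigma^1_1$. Hence it is not hyperarithmetical, arithmetical, or semidecidable [Rog].

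**Codes of embeddings.** A *code* is a sequence of maps $g_j\colon|K|\to\mathbb R^d$ with $\|g_j-g_{j+1}\|\le2^{-j}$, each linear on some iterated barycentric subdivision and rational at its vertices. Every continuous map is the limit of a code. The limit is injective if and only if for every $m$ there is a $j$ such that
$$\|g_j(x)-g_j(y)\|>2^{2-j}\quad\text{whenever }\|x-y\|\ge1/m .$$
This condition is arithmetical, so $\mathrm{TOP}_{k\to d}$ is in $\Sigma^1_1$. An embedding is *computable*, or *hyperarithmetical*, if it has such a code.

**Counter machines.** A *machine* has states $0,\dots,m$, two counters, and a finite nonempty set of transitions. A transition $\delta$ leads from a state $q_\delta$ to a state $q'_\delta$ and adds $\varepsilon_{\delta,i}\in\{-1,0,1\}$ to counter $i$. It may require certain counters to be zero, and counters may never become negative. Several transitions may be available at once.

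A computation is *recurring* if it starts in state $0$ with zero counters and visits state $0$ infinitely often.

**Theorem 2.1** ([HPS]; see [AH] for counter machines). *The existence of a recurring computation of a given machine is $\Sigma^1_1$-complete.*

The idea is that a machine can guess an infinite branch of a recursive tree, returning to state $0$ after each verified step.

**Intersection numbers.** Let $f,g$ be continuous maps of simplices $\sigma,\tau$ into $\mathbb R^d$, with $\dim\sigma+\dim\tau=d$. Suppose that $f(x)\ne g(y)$ on $\partial(\sigma\times\tau)$. The *intersection number* $f(\sigma)\cdot g(\tau)\in\mathbb Z_2$ is the degree modulo $2$ of
$$\partial(\sigma\times\tau)\to\mathbb R^d\setminus\{0\},\qquad (x,y)\mapsto f(x)-g(y).$$

It is stable under small perturbations, and for generic PL maps it is the parity of the number of crossings. If $f(x)=g(y)$ for just one pair $(x,y)$, it depends only on the maps near $x$ and $y$. The linking number modulo $2$ of cycles $\alpha$ and $\partial b$ is the sum of the intersection numbers of the simplices of $\alpha$ with those of $b$, whenever these are defined.

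**Recognizing Euclidean space.** The following theorem will supply the ambient space for our embeddings.

**Theorem 2.2** (Stallings [Sta1]). *Let $Z$ be a contractible smooth or PL manifold without boundary, of dimension $d\ge5$. If every compact subset of $Z$ lies in a compact set with connected and simply connected complement, then $Z$ is homeomorphic to $\mathbb R^d$.*

## 3. Equations in power series

Let $\mathcal A=\{r,s,t,e,e'\}$, and let $R$ be $\mathbb Z$ or $\mathbb Q$. We write $I_R$ for the ring of formal power series over $R$ in the noncommuting letters of $\mathcal A$ with zero constant term.

A *system* is a finite set of equations $p=0$, where $p$ is a noncommutative polynomial in the letters and in some unknowns, with integer coefficients and no constant term. The unknowns range over $I_R$.

**Proposition 3.1.** *From a machine $M$ one can compute a system $\mathcal E_M$ such that:*

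1. *if $M$ has a recurring computation, then $\mathcal E_M$ has a solution in $I_{\mathbb Z}$;*
2. *if $\mathcal E_M$ has a solution in $I_{\mathbb Q}$, then $M$ has a recurring computation.*

We call a condition *expressible* if it is equivalent to the solvability of a system in auxiliary unknowns, the same system for both choices of $R$.

**Lemma 3.2.** *The following conditions on $f\in I_R$ are expressible:*

- (a) *$f$ becomes zero when the letters are allowed to commute;*
- (b) *$f$ involves only letters from a given set $Y\subseteq\{r,s,t\}$.*

*Proof.* Consider any graph on the nonempty words in which adjacent words have equal length. Its components are finite. Hence $f$ is a possibly infinite $R$-linear combination of differences of adjacent words if and only if its coefficients sum to zero on every component.

For (a), use the equation
$$f=\sum_{a\in\mathcal A}(ag_a-g_aa)+\sum_{a,b\in\mathcal A}(ab-ba)g_{ab}.$$
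The corresponding graph joins $aw$ to $wa$ and $abw$ to $baw$, for all nonempty words $w$. A cyclic shift and an adjacent transposition generate the symmetric group. So the components are the classes of words under rearrangement, as required.

For (b), use the two equations
$$fc-cf=\sum_{y\in Y}(yg_{c,y}-g_{c,y}y),\qquad c\in\{e,e'\}.$$
Now an edge moves a letter of $Y$ from one end of a word to the other. If $w$ is a word over $Y$, then $wc$ and $cw$ are connected. So the equations are solvable when (b) holds.

Conversely, suppose that a word $w$ occurring in $f$ has a letter outside $Y$. Let $z$ be the first such letter, and choose $c\ne z$. In every word of the component of $wc$, the first letter outside $Y$ is $z$. So no word of $cf$ lies in this component. Moreover, $wc$ is its only word ending in $c$. The coefficients of $fc-cf$ therefore have nonzero sum on it. $\square$

We may thus use equations in the *commutative* ring $R[[r,s,t]]$, in which each unknown is a series without constant term in a prescribed subset of the variables. We represent a sequence $u=(u_n)_{n\ge1}$ by the series $u(s)=\sum u_ns^n$.

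**Lemma 3.3.** *The following conditions on sequences are expressible:*

- (a) *$w_n=u_n+v_n$ for all $n$;*
- (b) *$u_n=1$ for all $n$;*
- (c) *$u_1=0$ and $u_{n+1}=v_n$ for all $n$;*
- (d) *$w_n=u_nv_n$ for all $n$.*

*Proof.* The first three are $w=u+v$, $u=s+su$, and $u=sv$.

For (d), we first change variables. The equation
$$s\bigl(v(s)-\tilde v(t)\bigr)=(s-t)\,h(s,t)$$
is solvable for $h$ exactly when $\tilde v$ and $v$ have the same coefficients. So $v(t)$ is available, and similarly $w(r)$. Now consider
$$s\bigl(u(s)v(t)-w(r)-s\,f(r,s)-t\,g(r,t)\bigr)=(r-st)\,h(r,s,t).$$

Given a solution, substitute $r=st$. The series $sf(st,s)$ and $tg(st,t)$ contain no monomial $s^nt^n$, so $w_n=u_nv_n$.

Conversely, if (d) holds, take
$$f=\sum_{i>j}u_iv_j\,r^js^{i-j-1},\qquad g=\sum_{i<j}u_iv_j\,r^it^{j-i-1}.$$
The large bracket then vanishes at $r=st$, so it is divisible by $r-st$. The factor $s$ in front ensures that $h$ has no constant term. $\square$

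*Proof of Proposition 3.1.* Let $x=(q,c_1,c_2,\tau)$ consist of a state, two counters, and a timer, and let $x'$ be a second such tuple. For a transition $\delta$, let $F_\delta$ be the sum of the squares of
$$q-q_\delta,\quad q'-q'_\delta,\quad c_1'-c_1-\varepsilon_{\delta,1},\quad c_2'-c_2-\varepsilon_{\delta,2},$$
and of those counters $c_i$ that $\delta$ requires to be zero. Impose the equations
$$\prod_\delta F_\delta=0,\qquad q\,(\tau'-\tau+1)=0,$$
and require each of $c_1',c_2',\tau'$ to be the sum of the squares of four auxiliary variables.

By Lemma 3.3, some computable system $\mathcal E_M$ expresses that there is a sequence $x_1=0,x_2,x_3,\dots$ in $R^4$ in which every pair $(x_n,x_{n+1})$ satisfies these conditions.

A recurring computation gives such a sequence over $\mathbb Z$. Let $\tau_n$ be the number of steps until the machine is next in state $0$, with $\tau_n=0$ if $q_n=0$, and use Lagrange's four-square theorem.

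Conversely, consider such a sequence over $\mathbb Q$. By induction, its first three coordinates form a computation of $M$. The timer is nonnegative and drops by $1$ at every step taken from a nonzero state. Hence state $0$ occurs infinitely often. $\square$

## 4. Equations in groups

We call a homomorphism $\psi\colon\pi\to\Gamma$ *admissible* if

- it induces an isomorphism on $H_1(\,\cdot\,;\mathbb Z)$,
- it induces a surjection on $H_2(\,\cdot\,;\mathbb Z)$, and
- its image generates $\Gamma$ as a normal subgroup.

Our aim is an admissible homomorphism from a finitely presented group to a group that stores all of $I:=I_{\mathbb Z}$. We write $[g,h]=ghg^{-1}h^{-1}$.

### 4.1 Three groups

Let $G$ be the Steinberg group with generators $x_{ij}(u)$, for distinct $i,j\in\{1,\dots,5\}$ and $u\in I$, and relations
$$
\begin{aligned}
x_{ij}(u)x_{ij}(v)&=x_{ij}(u+v),\\
[x_{ij}(u),x_{kl}(v)]&=1&&(j\ne k,\ i\ne l),\\
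[x_{ij}(u),x_{jk}(v)]&=x_{ik}(uv)&&(i\ne k).
\end{aligned}
$$

Let $P$ be the finitely presented group with generators $x_{ij}(a)$, $a\in\mathcal A$, and relations
$$
\begin{aligned}
[x_{ij}(a),x_{kl}(b)]&=1&&(j\ne k,\ i\ne l),\\
[x_{ij}(a),x_{jk}(b)]&=[x_{im}(a),x_{mk}(b)]&&(i,j,k,m\text{ distinct}).
\end{aligned}
$$

Finally, let $H$ be the group of $5\times5$ matrices $1+Z$ with all entries of $Z$ in $I_{\mathbb Q}$. There are homomorphisms $P\to G\to H$. The first is the obvious one, and the second sends $x_{ij}(u)$ to $1+uE_{ij}$. We denote their composition by $\theta$.

**Lemma 4.1.** *The homomorphism $P\to G$ is admissible.*

*Proof.* Every $u\in I$ has a unique expression
$$u=\sum_{a\in\mathcal A}n_a\,a+\sum_{a\in\mathcal A}a\,u_a,\qquad n_a\in\mathbb Z,\ u_a\in I.\tag{1}$$
It follows that both abelianizations are free abelian with basis $x_{ij}(a)$. Since $x_{ij}(au_a)=[x_{im}(a),x_{mj}(u_a)]$, the image of $P$ normally generates $G$.

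For $H_2$, it suffices to show that a central extension $E\to G$ splits whenever $P\to G$ lifts to $E$. Indeed, this makes $H^2(G;\mathbb Q/\mathbb Z)\to H^2(P;\mathbb Q/\mathbb Z)$ injective, which is equivalent to the required surjectivity. We adapt the classical argument for Steinberg groups [Mil, §5].

For $g,h\in G$, let $\langle g,h\rangle\in E$ be the commutator of any lifts of $g$ and $h$.

*Step 1: $\langle x_{ij}(u),x_{kl}(v)\rangle=1$ for $j\ne k$, $i\ne l$.* For fixed $h$, the map $g\mapsto\langle g,h\rangle$ is a homomorphism from the centralizer of $h$ to the center of $E$. So the expression is additive in $u$ and in $v$.

It vanishes if $u=u'u''$. To see this, choose $m\notin\{i,j,k,l\}$. Then $x_{ij}(u)$ is the commutator of $x_{im}(u')$ and $x_{mj}(u'')$, both of which centralize $x_{kl}(v)$. By symmetry it vanishes if $v$ is a product. If $u$ and $v$ are letters, it vanishes by the relations of $P$. By (1), this covers all cases.

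*Step 2.* Fix $i\ne k$, and for $j\notin\{i,k\}$ put
$$\beta_j(u,v)=\langle x_{ij}(u),x_{jk}(v)\rangle .$$
This is a lift of $x_{ik}(uv)$. By Step 1 it commutes with all lifts of $x_{ij}(\cdot)$, $x_{jk}(\cdot)$, and $x_{ik}(\cdot)$, so $\beta_j$ is additive in each argument. We claim that
$$\beta_j(uv,w)=\beta_m(u,vw)\qquad(j\ne m).\tag{2}$$

Let $f,g,h$ be lifts of $x_{im}(u)$, $x_{mj}(v)$, $x_{jk}(w)$, and put $p=[f,g]$ and $q=[g,h]$. By Step 1, $f$ commutes with $h$, and $q$ commutes with both $p$ and $[p,h]$. Hence
$$fqf^{-1}=[pg,h]=pqp^{-1}[p,h]=[p,h]\,q .$$
Thus $[f,q]=[p,h]$, which is (2).

*Step 3.* There are three indices outside $\{i,k\}$. Applying (2) twice therefore shows that $\beta_j(u,v)$ is independent of $j$ when $u$ or $v$ is a product. For two letters this follows from the relations of $P$. So $\beta=\beta_j$ is independent of $j$, and $\beta(uv,w)=\beta(u,vw)$.

Choose lifts $\tilde x_{ik}(a)$ for the letters $a$. For $u$ as in (1), put
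$$y_{ik}(u)=\prod_a\tilde x_{ik}(a)^{n_a}\prod_a\beta(a,u_a).$$
This is a lift of $x_{ik}(u)$ and is additive in $u$. Also $y_{ik}(uv)=\beta(u,v)$. By additivity it suffices to check this for $u=a$, where it is the definition, and for $u=au'$, where it follows from $\beta(au',v)=\beta(a,u'v)$.

The elements $y_{ik}(u)$ thus satisfy all relations of $G$ and define a splitting. $\square$

### 4.2 Translating the equations

**Proposition 4.2.** *From a machine $M$ one can compute a finite set $\mathcal W_M$ of group equations with constants in $P$ such that:*

1. *if $M$ has a recurring computation, then $\mathcal W_M$ has a solution in $G$;*
2. *if $\mathcal W_M$ has a solution in $H$, with the constants interpreted by $\theta$, then $M$ has a recurring computation.*

*Proof.* After adding unknowns, every equation of $\mathcal E_M$ has one of the forms $u+v=w$, $uv=w$, or $u=a$ with $a\in\mathcal A$. For each unknown $u$ we introduce group unknowns $z^u_{ij}$, $i\ne j$. We translate the three forms as
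$$z^u_{12}z^v_{12}=z^w_{12},\qquad[z^u_{12},z^v_{23}]=z^w_{13},\qquad z^u_{12}=x_{12}(a).$$
We also add the equations
$$[z^u_{ij},x_{kl}(a)]=1\qquad(j\ne k,\ i\ne l,\ a\in\mathcal A)\tag{3}$$
and, for distinct $i,j,k,m$,
$$[z^u_{ij},x_{jk}(s)]=[z^u_{im},x_{mk}(s)],\qquad[x_{ij}(s),z^u_{jk}]=[x_{im}(s),z^u_{mk}].\tag{4}$$

A solution of $\mathcal E_M$ in $I$ gives the solution $z^u_{ij}=x_{ij}(u)$ in $G$.

Now take a solution in $H$, and write $z^u_{ij}=1+Z$. Comparing matrix entries in (3) gives
$$Z_{pk}=0\ \ (p\ne k),\qquad Z_{lq}=0\ \ (q\ne l),\qquad Z_{kk}\,a=a\,Z_{ll}.$$
So the only possible nonzero off-diagonal entry is $Z_{ij}$. The last identity forces each word of $Z_{kk}$ to begin with every letter $a$, so $Z_{kk}=Z_{ll}=0$. Every index occurs as some $k$ or some $l$, and hence $z^u_{ij}=1+u_{ij}E_{ij}$.

By (4), $u_{ij}$ does not change when one of its indices is changed, so it is independent of $(i,j)$. These series solve $\mathcal E_M$ in $I_{\mathbb Q}$, and Proposition 3.1 applies. $\square$

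**Lemma 4.3.** *Let $X\to U$ be a map of connected spaces of CW homotopy type with $H_2(U,X;\mathbb Q)=0$. Then every homomorphism $\pi_1(X)\to H$ factors through $\pi_1(U)$.*

*Proof.* Replace $U$ by the mapping cylinder. Let $H^{(m)}$ consist of the matrices $1+Z\in H$ in which $Z$ has no terms of degree less than $m$. Then $H=\varprojlim H/H^{(m)}$ and $H^{(1)}=H$. The quotient $V=H^{(m)}/H^{(m+1)}$ is a rational vector space and is central in $H/H^{(m+1)}$.

Suppose that the homomorphism has been extended to $\pi_1(U)\to H/H^{(m)}$. The only obstruction to lifting it to $H/H^{(m+1)}$, compatibly with the given lift on $X$, lies in $H^2(U,X;V)=0$. Induct and pass to the limit. $\square$

## 5. The complex

Fix $d\ge5$ for the rest of the paper.

### 5.1 The crossing gadget

The first gadget prevents an embedding from turning a crossing into a mere touching. It is the image of a complex of Van Kampen–Flores type, used by Segal and Spież [SS] and in the clause gadget of [MTW].

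**Lemma 5.1.** *Let $\sigma,\tau\subset\mathbb R^d$ be simplices of dimensions $p\ge q\ge2$, where $p+q=d$, that meet transversally in a point $x$ interior to both. Every neighborhood of $x$ contains a compact $p$-dimensional polyhedron $J$ such that $h(\sigma)\cdot h(\tau)=1$ for every topological embedding $h\colon\sigma\cup\tau\cup J\to\mathbb R^d$.*

*Proof.* Let $F$ be the complex on $\{0,1,\dots,d+2\}$ whose faces are the sets of size at most $p+1$ avoiding $0$ and the sets of size at most $q+1$ containing $0$. Of any two complementary vertex sets, exactly one is a face.

*A parity invariant.* Let $\varphi\colon F\to\mathbb R^d$ be a continuous map under which disjoint faces with dimension sum less than $d$ have disjoint images. Let $\nu(\varphi)$ be the sum of the intersection numbers over all unordered pairs of disjoint faces with dimension sum $d$.

By Van Kampen's argument, $\nu(\varphi)$ does not depend on $\varphi$. Indeed, we may assume that the maps are generic PL maps and join them by a generic homotopy. An intersection number changes only when two disjoint faces $\xi,\eta$ with dimension sum $d-1$ pass through each other. It then changes for each pair obtained by adding one vertex to $\xi$ or to $\eta$.

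Two vertices $u,w$ lie outside $\xi\cup\eta$. Exactly one of $\xi\cup\{u\}$ and $\eta\cup\{w\}$ is a face, and likewise with $u,w$ exchanged. So exactly two terms change.

*A map with one crossing.* Choose positive weights $w_1,\dots,w_{d+2}$ with sum $1$ such that $\mu=\sum iw_i$ lies in $(1,2)$. Consider the $2$-dimensional space of vectors
$$\lambda=\bigl(-\ell(\mu),\,w_1\ell(1),\dots,w_{d+2}\ell(d+2)\bigr),$$
where $\ell$ ranges over the affine functions of one variable. Their coordinates sum to zero. So there are $d+3$ points in $\mathbb R^d$ having exactly these affine dependences. They define a linear map $\gamma\colon F\to\mathbb R^d$.

An intersection of disjoint faces gives a nonzero $\lambda$ whose positive and negative supports are both faces. These supports cannot be complementary, so $\ell$ vanishes at one of $1,\mu,2,\dots,d+2$.

If $\ell$ vanishes at $1$ or at $\mu$, one support has at least $d+1$ elements and is not a face. If it vanishes at $j\ge2$, the supports are $\{1,\dots,j-1\}$ and $\{0,j+1,\dots,d+2\}$. Both are faces only for $j=p+2$, and then neither can be enlarged by $j$.

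Thus exactly one pair of disjoint faces meets. They have dimensions $p$ and $q$ and cross transversally in one interior point. In particular, $\nu(\gamma)=1$.

After an invertible affine transformation, these two faces lie in $\sigma$ and $\tau$, they cross at $x$, and $J=\gamma(F)$ is as small as we wish. Since $h$ is injective, only this pair contributes to $\nu(h\gamma)$. By locality, $h(\sigma)\cdot h(\tau)=\nu(h\gamma)=1$. $\square$

### 5.2 The frame

Let $B\subset\mathbb R^d$ be a $d$-simplex and let $S=\partial B$. Map a triangulated presentation complex of $P$ generically into a facet of $B$. Since $d-1\ge4$, only finitely many points get identified.

Choose a triangulation $T$ of $S$ in which the image is a subcomplex. Let $X$ be the union of the image and the $1$-skeleton of $T$. Then $X$ is a connected $2$-complex, and
$$\pi_1(X)=P*F_0$$
for a finitely generated free group $F_0$.

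Let $L$ be the subcomplex of the barycentric subdivision of $T$ spanned by the barycenters of the simplices not in $X$. These simplices have dimensions between $2$ and $d-1$, so $\dim L\le d-3$. Moreover, $S\setminus L$ deformation retracts onto $X$.

Choose an interior point $c_-$ of $B$ and a new vertex $c_+$, and put
$$A=(c_-*L)\cup(c_+*L).$$
Then $\dim A\le d-2$. In the $d$-sphere $B\cup(c_+*S)$, the complement of $A$ deformation retracts onto $X$.

**Lemma 5.2.** *There is a compact polyhedron $K_0$ of dimension at most $d-2$, with*
$$A\cup X\subseteq K_0\subseteq B\cup(c_+*L),$$
*such that every topological embedding $h\colon K_0\to\mathbb R^d$ satisfies*
$$H_2\bigl(\mathbb R^d\setminus h(A),\,h(X);\,\mathbb Q\bigr)=0.$$

*Proof.* For $i=1,2$, choose simplicial cycles $\beta$ forming a basis of $H_i(X;\mathbb Z_2)$, and cycles $\alpha$ forming a basis of $H_{d-1-i}(A;\mathbb Z_2)$.

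For each $\beta$, choose a PL chain $b$ in $B$ with $\partial b=\beta$ that meets $S$ only in $X$. By general position, we may assume that a simplex of $b$ and a simplex of any $\alpha$ of the complementary dimension are either disjoint or cross transversally. Each crossing is interior to both simplices and to $B$.

The parity of the number of crossings of $\alpha$ and $b$ is the linking number of $\alpha$ and $\beta$ in the sphere $B\cup(c_+*S)$. By Alexander duality, these parities form an invertible matrix for each $i$.

Let $K_0$ be the union of $A$, $X$, the supports of all the chains $b$, and a polyhedron $J\subset B$ from Lemma 5.1 for each crossing. The crossing simplices have dimensions $\{2,d-2\}$ or $\{3,d-3\}$. Since $d\ge5$, we have $\dim K_0\le d-2$.

Let $h$ be an embedding and put $U=\mathbb R^d\setminus h(A)$. By Lemma 5.1, the linking numbers modulo $2$ of the cycles $h(\alpha)$ and $h(\beta)$ form the same invertible matrices. Hence
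$$H_i(X;\mathbb Z_2)\to H_i(U;\mathbb Z_2)$$
is injective for $i=1,2$. By Alexander duality, which holds for all topological embeddings of $A$, these spaces have equal dimensions. So both maps are isomorphisms, and $H_2(U,h(X);\mathbb Z_2)=0$.

The group $H_2(U,h(X);\mathbb Z)$ is finitely generated, again by Alexander duality. It is therefore finite. $\square$

We triangulate $K_0$ so that $X$ is a subcomplex, and fix edge loops in $X$ representing the generators of $P$. These choices depend only on $d$.

### 5.3 The reduction

An *extension of $X$* is a complex obtained from $X$ by attaching finitely many loops at the base point and then finitely many $2$-cells.

Given a machine $M$, let $X_M$ be the extension with one loop for each unknown and one $2$-cell for each equation of $\mathcal W_M$. Put
$$K_M=K_0\cup_XX_M .$$
A triangulation of $K_M$ can be computed from $M$, and $\dim K_M\le d-2$. We show that $K_M$ embeds into $\mathbb R^d$ exactly when $M$ has a recurring computation.

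**From an embedding to a computation.** Let $h$ be an embedding of $K_M$, and put $U=\mathbb R^d\setminus h(A)$. This open set is connected, since $\dim A\le d-2$.

Extend $\theta$ to $\pi_1(X)=P*F_0$ by sending $F_0$ to the identity. By Lemmas 5.2 and 4.3, it factors through $\pi_1(U)$. Since $X_M$ is disjoint from $A$, we obtain a homomorphism
$$\pi_1(X_M)\to\pi_1(U)\to H$$
extending $\theta$. The images of the new loops solve $\mathcal W_M$. By Proposition 4.2, $M$ has a recurring computation.

**From a computation to an embedding.** Suppose that $M$ has a recurring computation. By Lemma 4.1, the homomorphism $P*F_0\to G*F_0$ is admissible. By Proposition 4.2, it extends to $\pi_1(X_M)$. Proposition 6.1 below then embeds $K_M$ into $S^d$. The image misses a point because $\dim K_M<d$, so $K_M$ embeds into $\mathbb R^d$.

## 6. Wild embeddings

**Proposition 6.1.** *Let $X_1$ be an extension of $X$. Suppose that some admissible homomorphism $\pi_1(X)\to\Gamma$ extends to $\pi_1(X_1)$. Then $B\cup(c_+*L)\cup_XX_1$ embeds topologically into $S^d$.*

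A thickening of $B\cup_XX_1$ usually has nontrivial homology. We remove this homology at the price of creating more, farther away. After infinitely many steps none is left, and $c_+$ becomes the point at infinity.

### 6.1 A sequence of complexes

**Lemma 6.2.** *Under the assumptions of Proposition 6.1, there are extensions $X_2,X_3,\dots$ of $X$ and maps $\varphi_j\colon X_j\to X_{j+1}$, equal to the identity on $X$, such that the induced maps $X_j/X\to X_{j+1}/X$ are trivial on $\pi_1$ and on $H_2$.*

*Proof.* Put $\pi=\pi_1(X)$. Enlarge the set of loops of $X_1$ to a set $Y$, possibly uncountable, so that the given homomorphism extends to a surjection
$$D=\pi*F(Y)\to\Gamma,$$
where $F(Y)$ is the free group on $Y$. Let $N$ be its kernel. The five-term exact sequence reads
$$H_2(\pi)\to H_2(\Gamma)\to N/[D,N]\to H_1(\pi)\oplus\mathbb Z^{(Y)}\to H_1(\Gamma)\to0 .$$
By admissibility, the exponent sums $k_y$, $y\in Y$, give an isomorphism $N/[D,N]\cong\mathbb Z^{(Y)}$.

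Choose $\rho_y\in N$ corresponding to the basis element $y$. Then every $\rho\in N$ can be written in $D$ as a finite product
$$\rho=\prod_y\rho_y^{\,k_y(\rho)}\prod_i[g_i,n_i],\qquad g_i\in D,\ n_i\in N.\tag{5}$$
Since $\pi$ normally generates $\Gamma$, we can also choose, for each $y\in Y$, an element $\omega_y$ in the normal closure of $\pi$ in $D$ with $y\omega_y^{-1}\in N$.

Suppose that $X_j$ has loops $Y_j\subset Y$ and $2$-cells $e_\rho$ attached along finitely many elements $\rho\in N$. This holds for $j=1$. Fix an expression (5) for each of these elements.

Give $X_{j+1}$ a $2$-cell for every $\rho_y$ and every $n_i$ in these expressions, and a $2$-cell for $y\omega_y^{-1}$ for every $y\in Y_j$. Let its set of loops consist of $Y_j$ and all letters of $Y$ occurring in these data. Only finitely many cells are used.

Let $\varphi_j$ be the identity on $X$ and on the loops $Y_j$. On $e_\rho$, let it be the null-homotopy given by (5).

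Every $y\in Y_j$ is trivial in $\pi_1(X_{j+1}/X)$, because $\omega_y$ is. On the cellular chains of the quotients, the commutators in (5) contribute zero, and so
$$\partial e_\rho=\sum_yk_y(\rho)\,y,\qquad(\varphi_j)_\#e_\rho=\sum_yk_y(\rho)\,e_{\rho_y}.$$
Thus $(\varphi_j)_\#$ factors through $\partial$ on $2$-chains, and it kills all $2$-cycles. $\square$

### 6.2 Proof of Proposition 6.1

We work with smooth manifolds and round corners as usual. Identify $B$ radially with the unit ball $B_1$. Let $B_j$ be the ball of radius $j$, and let
$$C=\{\lambda x:\lambda\ge1,\ x\in L\}.$$

**Thickening the complexes.** Attach to $B_j$, away from $C$, an orientable $1$-handle for every loop of $X_j$. The part of the resulting boundary outside $C$ is a connected $(d-1)$-manifold with fundamental group $\pi*F(Y_j)$. Represent the attaching words of the $2$-cells of $X_j$ by disjoint embedded circles in it.

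Choose a spin structure on the $1$-handlebody. Attach $2$-handles along the circles, using the framings for which the spin structure extends. Since $\pi_1(SO(d-2))=\mathbb Z_2$, there is exactly one such framing of each circle, up to homotopy.

Call the resulting compact spin manifold $Z_j$. It has handles of index at most $2$, and $Z_j\simeq X_j/X$. Within $Z_j$, we write $C$ for $C\cap B_j$. For $1\le i\le j$ we have a homotopy equivalence
$$Z_j\setminus(\operatorname{int}B_i\cup C)\simeq X_j\tag{6}$$
that restricts on $\partial B_i\setminus C$ to the retraction onto $X$.

**Nesting the thickenings.** We extend the inclusion $B_j\subset B_{j+1}$ to an embedding $Z_j\to\operatorname{int}Z_{j+1}$. Put
$$W=Z_{j+1}\setminus(\operatorname{int}B_j\cup C).$$
By (6), the map $\varphi_j$ prescribes homotopy classes in $W$ for the cores of the handles of $Z_j$.

First realize the cores of the $1$-handles by disjoint arcs in $W$, and thicken them so as to preserve the orientation. A twist by the generator of $\pi_1(SO(d-1))$ changes the induced spin structure along a handle. So we can also arrange to preserve the spin structure.

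Next realize the cores of the $2$-handles by discs in $W$. Since $d\ge5$, general position makes them embedded and mutually disjoint, with interiors outside the $1$-handlebody already embedded. The normal framing of each disc induces on its boundary the framing singled out by the spin structure. This is the attaching framing, so the discs thicken to embeddings of the $2$-handles.

The embedding $Z_j\to\operatorname{int}Z_{j+1}$ obtained in this way has two properties. Its image meets $C$ only in $C\cap B_j$. Up to homotopy, it is the map $X_j/X\to X_{j+1}/X$ induced by $\varphi_j$.

**The union is Euclidean.** Let $Z=\bigcup_jZ_j$, a smooth $d$-manifold without boundary. By Lemma 6.2, $\pi_1(Z)$ and $H_2(Z)$ are trivial. Its higher homology vanishes because each $Z_j$ is homotopy equivalent to a $2$-complex. Hence $Z$ is contractible.

Every compact subset of $Z$ lies in some $Z_j$. Turning the handles of $Z_j$ upside down, we obtain $Z$ from $Z\setminus\operatorname{int}Z_j$ by attaching handles of index at least $d-2\ge3$. These change neither $\pi_0$ nor $\pi_1$. Thus $Z\setminus Z_j$ is connected and simply connected. By Theorem 2.2, $Z$ is homeomorphic to $\mathbb R^d$.

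**The embedding.** The set $B_1\cup C$ is properly embedded in $Z$, because $C\cap Z_j=C\cap B_j$ for every $j$. Its closure in the one-point compactification $Z\cup\{\infty\}\cong S^d$ is therefore a copy of $B\cup(c_+*L)$, with $c_+=\infty$.

By (6), the inclusion of $X$ into $\partial B_1\setminus C$ extends to a map of $X_1$ into the manifold $Z\setminus(\operatorname{int}B_1\cup C)$. Use a collar to push $X_1\setminus X$ into the interior of this manifold. Since $2\dim X_1<d$, general position relative to $X$ turns the map into an embedding. Its image meets $B_1\cup C$ exactly in $X$, which completes the proof. $\square$

### 6.3 Proofs of the results of Section 1

**Proof of Theorem 1.1.** Membership in $\Sigma^1_1$ was shown in Section 2. By Section 5.3, the map $M\mapsto K_M$ reduces the problem of Theorem 2.1 to $\mathrm{TOP}_{(d-2)\to d}$. Since the input may have any dimension at most $k$, the same reduction works for $k=d-1$ and $k=d$. $\square$

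**Proof of Corollary 1.2.** For $k\le d-3$ this is Bryant's theorem. For $k\ge d-2$, the PL embeddable complexes form a semidecidable set, while the topologically embeddable ones do not. $\square$

**Proof of Corollary 1.3.** Being the code of an embedding of $K$ is an arithmetical condition. By Kleene's theorem on restricted quantification [Sac, Chapter III], the existence of a hyperarithmetical function satisfying an arithmetical condition is $\Pi^1_1$. So the complexes of dimension at most $d-2$ that have a hyperarithmetical embedding into $\mathbb R^d$ form a $\Pi^1_1$ set. By Theorem 1.1, it is a proper subset of the set of embeddable ones. $\square$
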